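\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\Spin{{\rm Spin}}
\def\Tors{{\rm Tors}}
\def\Wh{{\rm Wh}}
\def\ab{{\rm ab}}
\def\KC{\mathcal{KC}}
\def\HH{\mathsf H}
\def\TT{\mathsf T}
\def\DD{\mathsf D}

\begin{document}

\title[The $Y_k$--equivalence of closed three--manifolds]
{Nilpotent quotients, spin bordism, the Casson--Walker--Lescop invariant and the $Y_k$--equivalence of closed three--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify closed oriented $3$--manifolds up to $Y_3$--equivalence, with no assumption on their homology. The invariants are the class two nilpotent quotient of the fundamental group with its reduced fundamental class, the spin structures with their linking quadratic functions, the Rochlin function and the Casson--Walker--Lescop invariant. For every $k\geq 2$, we also classify them up to $Y_k$--equivalence and homology cobordism.
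\end{abstract}

\maketitle

\section{Introduction}

The \emph{$Y_k$--equivalence} of Goussarov and Habiro \cite{Habiro,GGP} is generated by diffeomorphisms and by \emph{$Y_k$--moves}, which are surgeries along connected graph claspers with $k$ nodes. Finite type invariants of degree less than $k$ are constant on its classes, and a basic problem of the theory is to describe those classes by classical invariants.

For arbitrary closed manifolds, this was done by Matveev for $k=1$ \cite{Matveev} and by Massuyeau for $k=2$ \cite{Mas}. The $Y_3$--equivalence was characterized by Habiro for homology spheres \cite{Habiro} and by Massuyeau and Meilhan for homology cylinders \cite{MM2}. The next degree has since been studied for homology cylinders \cite{NSS,FMS}. To our knowledge, no classification of all closed manifolds was known for any $k\geq 3$. See the survey \cite{Survey}, and \cite[Section 10.3.2]{Ohtsuki}, where the case $k=3$ is asked for spin and complex spin manifolds.

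\emph{We solve this problem for $k=3$, and we solve it up to homology cobordism for every $k$.} The statements involve the following invariants of a closed connected oriented $3$--manifold $M$.

We denote by $R_M:\Spin(M)\to\Z_{16}$ the Rochlin function, by $q_{M,\sigma}:\Tors\,H_1(M)\to\Q/\Z$ the linking quadratic function of a spin structure $\sigma$, and by $\lambda(M)\in\Q$ the Casson--Walker--Lescop invariant, normalized as in \cite{Lescop1}. We write $G=\Gamma_1G\supset\Gamma_2G\supset\cdots$ for the lower central series of a group, and we set
$$G_m(M):=\pi_1(M)/\Gamma_m\pi_1(M).$$
The canonical map $M\to BG_m(M)$ defines a homology class and, for each $\sigma$, a spin bordism class:
$$\mu_m(M)\in H_3(G_m(M)),\qquad \mu_m(M,\sigma)\in\Omega_3^{\Spin}(G_m(M)).$$
Let $m\geq3$. The commutators $[\dots[x_1,x_2],\dots,x_{m-1}]$ are central in $G_m(M)$. Hence an arbitrary element $x$ and two such commutators $u,v$ define a map $S^1\times S^1\times S^1\to BG_m(M)$, which we call a \emph{commutator torus}. Let $\overline\mu_m(M)$ be $\mu_m(M)$ modulo the subgroup generated by the commutator tori. Let $\overline\mu_m(M,\sigma)$ be $\mu_m(M,\sigma)$ modulo the subgroup generated by the commutator tori endowed with a spin structure that bounds on the circles $u$ and $v$.

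\begin{theorem}\label{th:Y3}
Two closed connected oriented $3$--manifolds $M$ and $M'$ are $Y_3$--equivalent if and only if there are an isomorphism $\psi:G_3(M)\to G_3(M')$ and a bijection $\Psi:\Spin(M')\to\Spin(M)$ with the following properties.
\begin{itemize}
\item[\rm(a)] $\psi_*\overline\mu_3(M)=\overline\mu_3(M')$.
\item[\rm(b)] $R_{M'}=R_M\circ\Psi$.
\item[\rm(c)] $\Psi$ is affine over the map $H^1(M';\Z_2)\to H^1(M;\Z_2)$ dual to the abelianization $\psi_\ab$ of $\psi$, and $q_{M,\Psi(\sigma')}=q_{M',\sigma'}\circ\psi_\ab$ for all $\sigma'$.
\item[\rm(d)] $\lambda(M)=\lambda(M')$.
\end{itemize}
Condition {\rm(d)} may be omitted when $b_1(M)\geq2$. Moreover, for any such pair, $\psi_\ab$ and $\Psi$ are induced by a sequence of $Y_3$--moves and diffeomorphisms.
\end{theorem}

The spin and complex spin cases follow, as does the classification up to $J_3$--equivalence (Section \ref{subsec:variants}).

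We call \emph{$Y_k$--cobordism} the equivalence relation generated by $Y_k$--moves and smooth integral homology cobordisms. Both operations transport spin structures, and two manifolds are $Y_k$--cobordant exactly when they are so for some choice of spin structures. It is therefore enough to state the spin case.

\begin{theorem}\label{th:Yk}
Let $k\geq2$ and $m=\lceil k/2\rceil+1$. Two closed connected spin $3$--manifolds $(M,\sigma)$ and $(M',\sigma')$ are $Y_k$--cobordant if and only if $R_M(\sigma)=R_{M'}(\sigma')$ and there is an isomorphism $\psi:G_m(M)\to G_m(M')$ such that
$$
\begin{cases}
\psi_*\mu_m(M,\sigma)=\mu_m(M',\sigma') & \text{if $k$ is even},\\
\psi_*\overline\mu_m(M,\sigma)=\overline\mu_m(M',\sigma') & \text{if $k$ is odd}.
\end{cases}
$$
\end{theorem}

For $k\geq4$, we do not classify the $Y_k$--equivalence itself. The direct generalization of Theorem \ref{th:Y3} is false in that range: the invariants of Theorem \ref{th:Yk}, together with $\lambda$, do not determine the $Y_4$--class (Example \ref{ex:sharp}).

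We now compare these results with earlier ones. Cochran, Gerges and Orr \cite{CGO} related the classes $\mu_m(M)$ to $(\pm1)$--surgeries along knots lying in $\Gamma_m\pi_1(M)$, and Section \ref{subsec:bordism} follows their method. Spin bordism over nilpotent groups was applied to mapping class groups by Heap \cite{Heap}. The proof of Theorem \ref{th:Y3} uses the results of \cite{MM1,MM2}. For homology cylinders, the looped claspers of degree two generate a group whose rank grows quadratically with the genus. We show that, in a closed manifold, this group collapses to a cyclic group.

Levine \cite{Levine} observed that looped claspers are trivial up to homology cobordism, which gives Theorem \ref{th:Yk} for homology spheres. Conant, Schneiderman and Teichner then computed the graded quotients $\mathsf Y_k$ of the $Y$--filtration on the homology cobordism group of homology cylinders, up to some $2$--torsion. Let $\mathfrak L$ be the free Lie ring on the homology of the surface, and let $\mathsf K_{4n+1}\subset\mathsf Y_{4n+1}$ be the kernel of the Johnson homomorphism. They obtained an exact sequence \cite[Theorem 6]{CST}
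\begin{equation}\label{eq:CST}
\mathfrak L_{n+1}\otimes\Z_2\stackrel{a_{n+1}}{\longrightarrow}\mathsf K_{4n+1}\longrightarrow\mathfrak L_{2n+2}\otimes\Z_2\longrightarrow0\qquad(n\geq1)
\end{equation}
and conjectured that $a_{n+1}$ is injective, which would produce ``higher-order Arf invariants'' of homology cylinders. No such invariant appears in Theorem \ref{th:Yk}, and its proof disproves that conjecture.

\begin{corollary}\label{cor:Arf}
The homomorphism $a_{n+1}$ is zero for every $n\geq1$.
\end{corollary}

Section \ref{sec:review} collects what we need about claspers, and Section \ref{sec:invariants} describes their effect on the above invariants. In Section \ref{sec:map}, we study a surgery map in degree two. Theorem \ref{th:Y3} is proved in Section \ref{sec:Y3}. Theorem \ref{th:Yk} and Corollary \ref{cor:Arf} are proved in Section \ref{sec:Yk}, which does not use the results of Sections \ref{sec:map} and \ref{sec:Y3}. An algebraic lemma is left to the appendix.

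All $3$--manifolds are smooth, compact, connected and oriented. They may have boundary in Sections \ref{sec:review}, \ref{subsec:bordism}, \ref{subsec:heavy} and \ref{subsec:links}, and cobordisms are then products along the boundary. Homology has integer coefficients by default.

\section{Review of calculus of claspers}\label{sec:review}

\subsection{Trees and gropes}

A \emph{tree} of \emph{degree} $d$ is a tree-shaped graph clasper with $d$ nodes and $d+2$ leaves. It is \emph{linear} if its nodes lie on one path. A tree of degree $1$ is a \emph{$Y$--graph}. A tree of degree $0$ is a \emph{basic clasper}; surgery along it is surgery along the framed link obtained by clasping its two leaves along its edge.

We write $M_T$ for the result of surgery along $T\subset M$, and $N(T)$ for a regular neighborhood of $T$. The \emph{parallel} of a leaf is its framed push-off to $\partial N(T)$. Meridians are always small and $0$--framed. Two claspers are \emph{equivalent} if they lie in a handlebody on which they have the same effect relative to the boundary.

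A \emph{grope} is either an annulus, or a genus one surface with one boundary component to which two gropes are attached, from opposite sides, along two curves meeting once. All gropes are embedded. The free ends of the annuli are the \emph{tips}, and their number is the \emph{class}. The boundary and the tips are framed by the surfaces, and the boundary represents an iterated commutator of the tips. Since a grope lies in a neighborhood of a graph, every iterated commutator in $\pi_1(M)$ arises from a grope, which may be chosen disjoint from any given graph.

We use the following standard facts \cite{Habiro,GGP,CT}; see also \cite{Survey}.

\begin{itemize}
\item[(C1)] If one leaf of a basic clasper is a meridian of a framed knot or band $K$, then surgery leaves $M$ unchanged and replaces $K$ by its band sum with the other leaf. In particular, a crossing change is a surgery along a basic clasper with two meridian leaves. A tree with a $0$--framed leaf bounding a disk whose interior misses the tree is equivalent to the empty clasper.
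\item[(C2)] A leaf bounding a grope that misses the rest of the clasper can be replaced by a branch of the same shape, whose leaves are the tips. Conversely, a branch of $T$ can be replaced by a leaf bounding such a grope in $N(T)$, whose tips are the parallels of the leaves of the branch. These replacements are equivalences.
\item[(C3)] The $Y_k$--equivalence is generated by surgeries along trees of degree at least $k$. By the IHX relation, surgery along a tree of degree $d$ is, up to $Y_{d+1}$--equivalence, a sequence of surgeries along linear trees of degree $d$.
\item[(C4)] Surgery along a tree $T$ of degree $d\geq1$ induces an isomorphism $G_{d+1}(M)\to G_{d+1}(M_T)$ and a bijection $\sigma\mapsto\sigma_T$ of spin structures. Both are characterized by being the identity outside any handlebody containing $T$. The surgery preserves the linking numbers of null-homologous knots disjoint from $T$.
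\end{itemize}
Equivalences of claspers respect the induced spin structures \cite[Lemma 2.4]{Mas}.

\subsection{Two properties of surgery along a tree}

The next two lemmas are essentially due to Habiro \cite{Habiro} and Levine \cite{Levine} respectively. Let $f$ be a leaf of a tree $T$ of positive degree. By (C2), $T$ is equivalent to a basic clasper with leaves $f$ and $c$, where $c$ bounds a grope. So surgery along $T$ is surgery along a link $f\cup f^*$, where $f^*$ is a band sum of $c$ with a meridian of $f$.

\begin{lemma}\label{lem:meridian}
The manifold $N(T)_T$ is a handlebody. The meridian of $f$ on $\partial N(T)$ bounds a grope in $N(T)_T$ whose tips are the parallels of the other leaves.
\end{lemma}

\begin{proof}
We check by induction on the degree that $N(T)_T$ is a boundary sum of solid tori having the parallels as longitudes. In degree $0$, it is the exterior of a clasp in a ball, and the claim holds. Let $S$ be a once-punctured torus with standard curves $\alpha,\beta$. By (C2), replacing a leaf by a node with two leaves amounts to gluing $S\times[0,1]$, along $\partial S\times[0,1]$, to an annulus around the parallel of that leaf. This replaces one solid torus by $S\times[0,1]$, which is a boundary sum of two solid tori with longitudes $\alpha\times0$ and $\beta\times1$.

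The knot $f^*$ bounds a grope that meets $f$ in a single point of its bottom surface. Remove a disk around this point, cap off $f^*$ with the surgery disk, and extend the new boundary to $\partial N(T)$ by an annulus. This is the required grope.
\end{proof}

\begin{lemma}\label{lem:Levine}
If $f$ is a $0$--framed unknot in $M$ (whose disk may meet $T$), then $M_T$ is homology cobordant to $M$.
\end{lemma}

\begin{proof}
Attach to $M\times[0,1]$ a $1$--handle with dotted circle $f$ and a $2$--handle along $f^*$. They cancel homologically, since $f$ and $f^*$ have linking number $\pm1$.
\end{proof}

\section{The invariants and surgery}\label{sec:invariants}

\subsection{Bordism and surgery along a link}\label{subsec:bordism}

Let $m\geq2$. A framed link $L\subset M$ is \emph{$m$--admissible} if its components lie in $\Gamma_m\pi_1(M)$ and its linking matrix $Q$ is unimodular.

\begin{lemma}\label{lem:trace}
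Let $W$ be the trace of the surgery along an $m$--admissible link $L$. The meridians of $L$ lie in $\Gamma_m\pi_1(M_L)$, and the maps $G_m(M)\to G_m(W)\leftarrow G_m(M_L)$ are isomorphisms.
\end{lemma}

\begin{proof}
In $\pi_1(M\setminus L)$, the $i$--th framed longitude is the product of an element of $\Gamma_m$ and of conjugates of meridians, the $j$--th meridian having total exponent $Q_{ij}$. Let $N$ be the normal subgroup of $G_m(M_L)$ generated by the meridians. As $Q$ is unimodular, $N=[N,G_m(M_L)]$, so $N$ is trivial by nilpotency. Finally, $\pi_1(W)$ is the quotient of $\pi_1(M)$ by the components of $L$, and of $\pi_1(M_L)$ by their meridians.
\end{proof}

\begin{lemma}\label{lem:trading}
Let $W$ be a connected oriented cobordism from $M$ to $M'$, with a homomorphism $\pi_1(W)\to G$ inducing isomorphisms $G_m(M)\simeq G\simeq G_m(M')$. Then $M'=M_L$ for an $m$--admissible link $L$ whose trace induces the same isomorphism.

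If $W$ is spin and its signature is divisible by $16$, we can arrange that $Q$ is a sum of blocks $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and that the trace is a spin cobordism between the given spin structures.
\end{lemma}

\begin{proof}
Decompose $W$ into handles of indices $1$, $2$ and $3$. Since $\pi_1(M)\to G$ is onto, the core of each $1$--handle can be closed up in $M$ to a circle that is trivial in $G$. Surgery on this circle trades the $1$--handle for a $2$--handle. It preserves the signature and, for the right framing, the spin structure. We trade the $3$--handles in the same way, starting from $M'$. Now $W$ is the trace of a link $L$ whose components are trivial in $G$. We have $H_1(M')\simeq H_1(M)\oplus{\rm Coker}\,Q$ and $H_1(M')\simeq H_1(M)$, so $Q$ is unimodular.

In the spin case, we first make the signature zero by connected sums with $\pm K3$. Then $Q$ is even, unimodular and of signature zero, so handle slides bring it to the stated form.
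\end{proof}

\subsection{Bordism classes and surgery along a tree}

\begin{lemma}\label{lem:tori}
Let $m\geq3$, and let $T$ be a linear tree of degree $2m-3$ in a closed spin manifold $(M,\sigma)$. Identify $G_m(M_T)$ with $G_m(M)$ by {\rm(C4)}. Then $\mu_m(M_T,\sigma_T)-\mu_m(M,\sigma)$ is the class of a commutator torus whose spin structure bounds on $u$ and $v$. Every such class, and its opposite, arises in this way.
\end{lemma}

\begin{proof}
The middle node of $T$ carries one leaf $x$ and two linear branches with $m-1$ leaves each. By (C2), $T$ is equivalent to a $Y$--graph $Y$ with leaves $x,u,v$, where $u$ and $v$ bound gropes and represent commutators of length $m-1$. The maps from $M$ and $M_Y$ to $BG_m(M)$ can be chosen to agree outside $N(Y)$. So the difference is represented by $(-N(Y))\cup N(Y)_Y$.

This manifold is the $0$--surgery along the Borromean rings, and the leaves are their meridians. It is thus a $3$--torus in which the leaves are the coordinate circles with their product framings (compare \cite[Lemma 3.2]{Mas}). The spin structure bounds on $u$ and $v$, because these knots bound surfaces in $M$ that induce their framings.

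Conversely, the homotopy classes of the leaves of $T$ and the framing of $x$ can be chosen freely. Replacing $x$ by $x^{-1}$ changes the sign of the class.
\end{proof}

\begin{corollary}\label{cor:invariance}
Let $k\geq2$ and $m=\lceil k/2\rceil+1$. Two $Y_k$--equivalent closed spin manifolds are related by a sequence of $Y_k$--moves and diffeomorphisms whose induced isomorphism on $G_m$ preserves the spin class $\mu_m$ if $k$ is even, and $\overline\mu_m$ if $k$ is odd.
\end{corollary}

\begin{proof}
By repeated use of (C3), we need only consider linear trees of degree at least $k$ and trees with at least $3m$ leaves. Linear trees of degree $2m-3$ occur only for $k$ odd, and Lemma \ref{lem:tori} applies to them. Each of the other trees has an edge with at least $m$ leaves on both sides. By (C2), it is equivalent to a basic clasper whose leaves bound disjoint gropes of class at least $m$. The associated link is $m$--admissible and $0$--framed. By Lemma \ref{lem:trace}, its trace is a spin bordism over $G_m(M)$, and it is a product outside $N(T)$.
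\end{proof}

\subsection{The Casson--Walker--Lescop invariant}

The invariant $\lambda$ is of finite type, of degree at most $2$: see \cite{Lescop2} for $b_1=0$ and \cite{Torsion} for $b_1>0$. In particular, it is preserved by $Y_3$--moves, as stated in \cite[Section 8.4]{Habiro}. We need two formulas from \cite{Lescop1}. If $Z$ is a homology sphere, then $\lambda(Z)$ is its Casson invariant and
\begin{equation}\label{eq:sum}
\lambda(M\sharp Z)=\lambda(M)+|H_1(M)|\,\lambda(Z),
\end{equation}
where $|H_1(M)|=0$ if $H_1(M)$ is infinite. If $b_1(M)=1$, then
\begin{equation}\label{eq:b1}
\lambda(M)=\tfrac12\Delta_M''(1)-\tfrac1{12}|\Tors\,H_1(M)|,
\end{equation}
where $\Delta_M$ is the symmetric Alexander polynomial with $\Delta_M(1)=|\Tors\,H_1(M)|$.

\section{A surgery map in degree two}\label{sec:map}

In this section, we fix a closed manifold $M$ with a Heegaard splitting $V_-\cup V_+$ of genus $g\geq3$. We give a criterion for the insertion of a homology cylinder along the Heegaard surface to be a $Y_3$--equivalence.

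\subsection{Homology cylinders in $M$}

Let $\Sigma$ be the Heegaard surface minus an open disk, and let $U=\Sigma\times[-1,1]\subset M$. The complement of $U$ is a regular neighborhood of a graph. Let $H=H_1(\Sigma)$, with intersection form $\langle-,-\rangle$. Let $A,B\subset H$ be the Lagrangians spanned by the meridian curves of $V_-$ and $V_+$, and set
$$X:=H_1(M)=H/(A+B).$$
A framed knot $x\subset U$ defines an affine function $\overline x:\Spin(U)\to\Z_2$, which vanishes on the structures that bound on $x$. Every affine function has this form. The set $\Spin(M)\subset\Spin(U)$ is the common zero set of the functions $\overline z$, where $z$ runs over the meridian curves of $V_-$ and $V_+$.

A \emph{homology cylinder} $C$ is a manifold with the same boundary and the same homology, relative to the boundary, as $U$. Equivalently, it is $Y_1$--equivalent to $U$ \cite{Habiro,MM2}. Let $M_C$ be $M$ with $U$ replaced by $C$. There are canonical identifications $H_1(M_C)=X$ and $\Spin(M_C)=\Spin(M)$, which we call the \emph{marking}. They can be read on either copy of $\Sigma$ in $\partial C$, and they satisfy condition (c) of Theorem \ref{th:Y3} by \cite[Section 3.1]{Mas}. We write $C\equiv C'$ if $M_C$ and $M_{C'}$ are related by a sequence of $Y_3$--moves and diffeomorphisms that respects the markings.

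For an Abelian group $E$, let $\gamma:E\to\Wh(E)$ be Whitehead's universal quadratic map. There is a homomorphism $S^2E\to\Wh(E)$ given by $e\cdot e'\mapsto\gamma(e+e')-\gamma(e)-\gamma(e')$. We set
$$\TT(X):=S^2(\Lambda^2X)/{\rm IHX},\qquad\DD(X):=\Wh(\Lambda^2X)/{\rm IHX},$$
and likewise for $H$, where IHX is spanned by the elements
$$(x\wedge y)\cdot(z\wedge w)+(y\wedge z)\cdot(x\wedge w)+(z\wedge x)\cdot(y\wedge w).$$
By Lemma \ref{lem:Whitehead}, $\TT(X)$ is a subgroup of $\DD(X)$.

Let $\KC$ be the monoid of homology cylinders acting trivially on $\pi_1(\Sigma)/\Gamma_3$. We use the following results of \cite{Habiro,MM1,MM2}.

\begin{itemize}
\item[(H1)] The action on $\pi_1(\Sigma)/\Gamma_4$ defines the second Johnson homomorphism $\tau_2:\KC\to\DD(H)$. Here $\DD(H)$ is embedded in ${\rm Hom}(H,\mathfrak L_3)$ by $\gamma(\omega)\mapsto(x\mapsto[\iota_x\omega,\omega])$, where $\iota_x(y\wedge z)=\langle x,y\rangle z-\langle x,z\rangle y$.
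\item[(H2)] The Birman--Craggs homomorphism assigns to $C$ a polynomial function $\beta(C):\Spin(U)\to\Z_2$, and $R_{M_C}-R_M=8\beta(C)$ on $\Spin(M)$. For a $Y$--graph with leaves $x,y,z$, we have $\beta(U_Y)=\overline x\,\overline y\,\overline z$. If $C\in\KC$, then $\beta(C)$ has degree at most $2$. Moreover, $C$ is $Y_2$--equivalent to $U$ if and only if $C\in\KC$ and $\beta(C)=0$.
\item[(H3)] The $Y_3$--classes of cylinders that are $Y_2$--equivalent to $U$ form an Abelian group $\mathcal Y$. It is generated by the connected Jacobi diagrams with two trivalent vertices, whose legs are totally ordered and colored by $H$. A diagram stands for a clasper whose leaves are horizontal, represent the colors, and are stacked in the given order. The AS, IHX and multilinearity relations hold, and a diagram with a looped edge vanishes. Exchanging two consecutive legs colored $x,y$ changes a diagram by $\pm\langle x,y\rangle$ times the diagram obtained by gluing them (the \emph{STU relation}).
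\end{itemize}

Let $\HH(x,y|z,w)$ be the $H$--shaped diagram with legs $x<y<z<w$, where $x$ and $y$ share a vertex. Let $\Phi(x,y)$ be the circle with two legs $x<y$, and let $\Theta$ be the theta graph. Then $\tau_2$ sends $\HH(x,y|z,w)$ to $\pm(x\wedge y)\cdot(z\wedge w)$, with a universal sign, and vanishes on $\Phi(x,y)$ and $\Theta$ \cite{MM2}. We denote by $\overline\tau_2:\KC\to\DD(X)$ the reduction of $\tau_2$.

\subsection{Looped diagrams}

Let $\mathcal N\subset\mathcal Y$ be generated by the diagrams whose lowest leg is colored by $A$ or whose highest leg is colored by $B$. By multilinearity and AS, each element of $\mathcal N$ is a sum of diagrams in which that leg is colored by a meridian curve. As $\mathcal Y$ is Abelian, the corresponding claspers can be placed next to $V_-$ or $V_+$, where they are removed one at a time by (C1). So $C\mapsto M_C$ defines a \emph{surgery map} from $\mathcal Y/\mathcal N$ to the set of $\equiv$--classes.

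Let $\mathcal L\subset\mathcal Y/\mathcal N$ be generated by $\Theta$ and the $\Phi(x,y)$.

\begin{lemma}\label{lem:kernel}
The kernel of $\overline\tau_2:\mathcal Y/\mathcal N\to\DD(X)$ is $\mathcal L$.
\end{lemma}

\begin{proof}
Modulo $\mathcal L$, the order of the legs is irrelevant, so a diagram with any color in $A+B$ vanishes. Hence $\TT(X)$ surjects onto $(\mathcal Y/\mathcal N)/\mathcal L$. The composition of this surjection with $\overline\tau_2$ is, up to sign, the injection $\TT(X)\to\DD(X)$.
\end{proof}

\begin{lemma}\label{lem:cyclic}
The group $\mathcal L$ is cyclic. It is trivial if $b_1(M)\geq2$.
\end{lemma}

\begin{proof}
We compute in $\mathcal Y/\mathcal N$. By IHX, $\HH(x,x|z,w)$ is the difference of two diagrams that differ only by the order of the two legs colored $x$. As $\langle x,x\rangle=0$, the STU relation gives
\begin{equation}\label{eq:alt}
\HH(x,x|z,w)=0.
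\end{equation}
So $\HH(x,y|z,w)$ is antisymmetric in $x,y$, and it depends only on their classes modulo $A$. If $b\in B$, moving the leg $b$ to the top gives
\begin{equation}\label{eq:brane}
\HH(x,b|z,w)=\pm\langle b,z\rangle\Phi(x,w)\pm\langle b,w\rangle\Phi(x,z),
\end{equation}
which is a form of the brane relations of \cite{GGP}.

Put the map $B\to H/A$ in Smith normal form. We get a basis $(b_i)$ of $B$ and elements $e_i\in H$ forming a basis of $H/A$, with $b_i=n_ie_i$ modulo $A$ and $n_1|n_2|\cdots|n_g$. Exactly $b_1(M)$ of the $n_i$ vanish, namely the last ones. Choose $f_j\in H$ with $\langle b_i,f_j\rangle=\delta_{ij}$; they form a basis of $H/B$.

The diagram $\Phi(x,y)$ depends only on $x$ modulo $A$ and $y$ modulo $B$, and $\Theta=\pm(\Phi(b_1,f_1)-\Phi(f_1,b_1))$. So $\mathcal L$ is generated by the elements $\phi_{ij}:=\Phi(e_i,f_j)$. For $i\neq j$, (\ref{eq:alt}) and (\ref{eq:brane}) give
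$$0=n_i\HH(e_i,e_i|f_i,f_j)=\HH(e_i,b_i|f_i,f_j)=\pm\phi_{ij}.$$
For $i<g$, set $h_i:=\HH(e_i,e_g|f_i,f_g)$. The same relations give
$$n_gh_i=\HH(e_i,b_g|f_i,f_g)=\pm\phi_{ii},\qquad n_ih_i=-\HH(e_g,b_i|f_i,f_g)=\pm\phi_{gg}.$$
Since $n_i$ divides $n_g$, each $\phi_{ii}$ is a multiple of $\phi_{gg}$. If $b_1(M)\geq2$, then $n_{g-1}=0$ and so $\phi_{gg}=0$.
\end{proof}

\begin{lemma}\label{lem:lambda}
The map $C\mapsto\lambda(M_C)-\lambda(M)$ is an injective homomorphism $\mathcal L\to\Q$.
\end{lemma}

\begin{proof}
It is well defined and additive on $\mathcal Y/\mathcal N$ because $\lambda$ has degree at most $2$. By Lemma \ref{lem:cyclic}, it suffices to show that it is nonzero on $\mathcal L$ when $b_1(M)\leq1$. By (H2) and Lemma \ref{lem:kernel}, any $C\in\KC$ with $\tau_2(C)=0$ and $\beta(C)=0$ represents an element of $\mathcal L$.

If $b_1(M)=0$, take $C=U\sharp Z$ with $\lambda(Z)=2$ and apply (\ref{eq:sum}). If $b_1(M)=1$, choose a knot in $U$ that generates $X/\Tors\,X$. Replace its tubular neighborhood by the exterior of the square knot, exchanging meridian and longitude. Since the square knot is slice, the resulting cylinder $C$ is homology cobordant to $U$, so it has the required properties. The Alexander polynomial is multiplied by $(t-1+t^{-1})^2$. By (\ref{eq:b1}), $\lambda$ increases by $2|\Tors\,X|$.
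\end{proof}

\subsection{Surgery along a link in $U$}

Let $L\subset U$ be a $2$--admissible link with linking matrix $Q$, and let $W$ be the trace of the surgery on $M$. Let $\omega_i\in\Lambda^2H=\Gamma_2\pi_1(U)/\Gamma_3\pi_1(U)$ be the class of $L_i$. Let $\widehat L_i\in H_2(W;\Z_2)$ be the class of the core of the $i$--th handle, capped off by a Seifert surface lying in $U$.

For $\sigma\in\Spin(M)$ and $\sigma'\in\Spin(M_L)$, let $w(\sigma,\sigma')\in H_2(W;\Z_2)$ be dual to the obstruction to extending both structures over $W$. Translating $\sigma$ by $y\in H^1(M;\Z_2)$ adds to $w(\sigma,\sigma')$ the Poincar\'e dual of $y$, which lies in the subgroup $H_2(M;\Z_2)$ of $H_2(W;\Z_2)$.

The formula below extends Morita's formula for a separating Dehn twist \cite{Morita}; see \cite{KM} for the case of a knot.

\begin{lemma}\label{lem:link}
The cylinder $U_L$ belongs to $\KC$, and
$$\pm\tau_2(U_L)=\sum_i(Q^{-1})_{ii}\,\gamma(\omega_i)+\sum_{i<j}(Q^{-1})_{ij}\,\omega_i\cdot\omega_j.$$
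The marking identifies $\sigma$ with $\sigma'$ if and only if $w(\sigma,\sigma')=\sum_ic_i\widehat L_i$, where $(c_i)$ is the solution of $\sum_jQ_{ij}c_j=Q_{ii}$ modulo $2$.
\end{lemma}

\begin{proof}
As $Q$ is unimodular, $U_L$ is a homology cylinder. By Stallings' theorem, the graded Lie ring of its fundamental group is $\mathfrak L$. The meridians $m_j$ lie in $\Gamma_2$, and the longitudes give the relations $\omega_i+\sum_jQ_{ij}[m_j]=0$ in $\Lambda^2H$.

Let $x$ be a based loop in $\Sigma$, with top and bottom copies $x_\pm$. The square $x\times[-1,1]$ expresses $x_+x_-^{-1}$ as a product of elements $g_pm_j^{\varepsilon_p}g_p^{-1}$, one for each crossing $p$ of $x$ with the projection of a component $L_j$. For fixed $j$, we have $\sum_p\varepsilon_p=0$. Moreover $\sum_p\varepsilon_p[g_p]=\pm\iota_x\omega_j$ in $H$, with a universal sign. Indeed, this sum is a homotopy invariant, and a commutator $[y,z]$ contributes $\pm(\langle x,y\rangle z-\langle x,z\rangle y)$ to it. Hence $x_+x_-^{-1}$ lies in $\Gamma_3$, with class $\pm\sum_{i,j}(Q^{-1})_{ij}[\iota_x\omega_i,\omega_j]$. This is the stated formula.

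If the marking identifies $\sigma$ with $\sigma'$, the two structures agree outside $U$. Then $w(\sigma,\sigma')$ is supported in the part of $W$ lying over $U$, so it is a combination of the $\widehat L_i$. Its coefficients are given by Wu's formula. The converse holds because $w(\sigma,\sigma')$ and $\sigma'$ determine $\sigma$.
\end{proof}

\subsection{A criterion for $Y_3$--equivalence}

\begin{proposition}\label{prop:criterion}
Let $C\in\KC$ be such that $\beta(C)$ vanishes on $\Spin(M)$.
\begin{itemize}
\item[\rm(i)] The element $\overline\tau_2(C)$ belongs to $\TT(X)$.
\item[\rm(ii)] If $\overline\tau_2(C)=0$, and if $\lambda(M_C)=\lambda(M)$ or $b_1(M)\geq2$, then $C\equiv U$.
\end{itemize}
\end{proposition}

\begin{proof}
Complete a maximal independent family of the functions $\overline z$, for $z$ a meridian curve, to affine coordinates on $\Spin(U)$. In these coordinates, we see that $\beta(C)$ is a sum of products $\overline z\,\overline x$, where $z$ is a meridian curve and $x$ is a framed knot.

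For each product, take a $Y$--graph with leaves $z$, $x$ and a $(+1)$--framed unknot. We put $z$ at the bottom of $U$ if it is a meridian curve of $V_-$, and at the top otherwise. Then $\beta(U_Y)=\overline z\,\overline x$. By (C2) and Lemma \ref{lem:link}, $U_Y\in\KC$ and $\tau_2(U_Y)=\pm\gamma(z\wedge x)$, so $\overline\tau_2(U_Y)=0$. Stack these cylinders below or above $C$ accordingly, and call the result $C'$. By (C1), we have $C'\equiv C$. Also $\overline\tau_2(C')=\overline\tau_2(C)$ and $\beta(C')=0$.

By (H2), $C'$ defines an element of $\mathcal Y$, which proves (i). Under the assumptions of (ii), its class in $\mathcal Y/\mathcal N$ lies in $\mathcal L$ by Lemma \ref{lem:kernel}, and it vanishes by Lemmas \ref{lem:cyclic} and \ref{lem:lambda}.
\end{proof}

\section{Characterization of the $Y_3$--equivalence relation}\label{sec:Y3}

\subsection{Plain manifolds: proof of Theorem \ref{th:Y3}}

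If $M$ and $M'$ are $Y_3$--equivalent, take the pair $(\psi,\Psi)$ induced by the moves of Corollary \ref{cor:invariance}. It satisfies (a) by that corollary, (b) and (c) by \cite[Section 3]{Mas}, and (d) because $\lambda$ has degree at most $2$.

Conversely, let $(\psi,\Psi)$ satisfy the conditions. We construct a cylinder $C$ to which Proposition \ref{prop:criterion} applies, such that $M_C=M'$ with marking $(\psi_\ab,\Psi)$. We use the following remark. The kernel of $\pi_1(U)\to\pi_1(M)$ is normally generated by the meridians of the graph complementary to $U$. So, by pushing fingers of a component of a link across that graph, we can give this component any class in $\pi_1(U)$ that lifts its class in $\pi_1(M)$. This moves no other component, and it preserves the isotopy class of the link in $M$.

\medskip\noindent\emph{Step 1: a surgery presentation.}
By (a) and Lemma \ref{lem:tori}, we can modify $M'$ by $Y_3$--moves so that $\psi_*\mu_3(M)=\mu_3(M')$. The other conditions still hold for the transported pair. Oriented bordism agrees with homology in dimension $3$. So Lemma \ref{lem:trading} gives a $3$--admissible link $L$ with $M_L=M'$, whose trace $W$ induces $\psi$.

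Place $L$ in $U$ with all components in $\Gamma_3\pi_1(U)$, so that all the $\omega_i$ vanish. The marking defined by $U_L$ is $(\psi_\ab,\Psi_0)$ for some bijection $\Psi_0$.

\medskip\noindent\emph{Step 2: correcting the spin structures.}
Both $\Psi$ and $\Psi_0$ satisfy (c). Hence $\Psi=\Psi_0+y$ for some $y\in H^1(M;\Z_2)$ with $q_{M,\sigma+y}=q_{M,\sigma}$. Since $q_{M,\sigma+y}-q_{M,\sigma}=\frac12y$ on $\Tors\,X$, the class $y$ vanishes on torsion. It is therefore dual to a closed connected oriented surface $F\subset M$.

We can assume that $F$ is transverse to $L$ and meets the complement of $U$ in disks. Choose a disk $D\subset F\setminus L$ containing all of them, and let $K=\partial D$ with framing $+1$. Then $M_{L\cup K}=M'$, with trace $W\sharp\mathbb{CP}^2$. The class $w(\sigma,\sigma')$ changes by $[\mathbb{CP}^1]$. On the other hand, $F\setminus{\rm int}\,D$ is a Seifert surface for $K$ in $U$, so $\widehat K=[\mathbb{CP}^1]+[F]$. By Lemma \ref{lem:link}, the marking defined by $C_1:=U_{L\cup K}$ is $(\psi_\ab,\Psi_0+y)=(\psi_\ab,\Psi)$.

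\medskip\noindent\emph{Step 3: correcting the Johnson homomorphism.}
Let $\omega\in\Lambda^2X$ be the image of the class of $K$, so that $\overline\tau_2(C_1)=\pm\gamma(\omega)$. By (b), $\beta(C_1)$ vanishes on $\Spin(M)$. Proposition \ref{prop:criterion}(i) and Lemma \ref{lem:Whitehead} then show that $\omega=-2\eta$ for some $\eta\in\Lambda^2X$.

Choose a $0$--framed null-homologous knot $K'\subset U$ whose class maps to $\eta$, and whose linking numbers with $L\cup K$ vanish. Let $K''$ be a meridian of $K'$. As $K$ is trivial in $\pi_1(M)$, we can isotope $K''$ in $M$ until it has the same class as $K$ in $\pi_1(U)$. Set $C:=U_{L\cup K\cup K'\cup K''}$.

In $M$, the components $K'$ and $K''$ cancel, so $M_C=M'$. Their trace is a spin cobordism from $M'$ to itself, which induces the identity on $H_1(M')$ and on $\Spin(M')$, and their coefficients $c_i$ are zero. By Lemma \ref{lem:link}, the marking is still $(\psi_\ab,\Psi)$, and
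$$\pm\overline\tau_2(C)=\gamma(\omega)+\omega\cdot\eta=4\gamma(\eta)-4\gamma(\eta)=0.$$
By (b), $\beta(C)$ vanishes on $\Spin(M)$. Proposition \ref{prop:criterion}(ii) gives $C\equiv U$, and it uses (d) only when $b_1(M)\leq1$. This proves all the assertions of Theorem \ref{th:Y3}. \qed

\subsection{Additional structures and the $J_3$--equivalence}\label{subsec:variants}

The last assertion of Theorem \ref{th:Y3} gives the spin case at once.

\begin{corollary}
Two closed spin manifolds $(M,\sigma)$ and $(M',\sigma')$ are $Y_3$--equivalent if and only if some pair $(\psi,\Psi)$ satisfies {\rm(a)--(d)} and $\Psi(\sigma')=\sigma$.
\end{corollary}

A complex spin structure $\alpha$ is determined by its quadratic function $\phi_{M,\alpha}$ on $H_2(M;\Q/\Z)$, and clasper surgery preserves this function \cite[Section 5.3]{Mas}. So $(M,\alpha)$ and $(M',\alpha')$ are $Y_3$--equivalent if and only if some pair satisfies (a)--(d) and the dual of $\psi_\ab$ identifies $\phi_{M,\alpha}$ with $\phi_{M',\alpha'}$.

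The \emph{$J_3$--equivalence} is generated by cutting along a surface $S$ with one boundary component and regluing by a diffeomorphism $h$ that acts trivially on $\pi_1(S)/\Gamma_4$.

\begin{corollary}
Two closed manifolds are $J_3$--equivalent if and only if there are a pair $(\psi,\Psi)$ satisfying {\rm(a)} and {\rm(c)} and an integer $n$ such that
$$R_{M'}=R_M\circ\Psi+8n,\qquad\lambda(M')=\lambda(M)+n\,|H_1(M)|.$$
\end{corollary}

\begin{proof}
By \cite[Theorem A]{MM2}, the $Y_3$--class of a homology cylinder is determined by its action on $\pi_1(S)/\Gamma_4$, the quadratic part of its Alexander polynomial and its Casson invariant. The first two are trivial for the mapping cylinder of $h$, which is therefore $Y_3$--equivalent to the connected sum of the trivial cylinder with a homology sphere. Conversely, $Y_3$ implies $J_3$, and all homology spheres are $J_3$--equivalent \cite{Pitsch}. So $M'$ is $J_3$--equivalent to $M$ if and only if it is $Y_3$--equivalent to $M\sharp Z$ for some homology sphere $Z$. Apply Theorem \ref{th:Y3} and (\ref{eq:sum}) with $n=\lambda(Z)$.
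\end{proof}

\section{Characterization of the $Y_k$--cobordism relation}\label{sec:Yk}

We fix $m\geq2$, and we write $\approx$ for the $Y_{2m-2}$--cobordism of spin manifolds. The diffeomorphisms and homology cobordisms of Sections \ref{subsec:heavy} and \ref{subsec:links} are trivial outside a handlebody. They therefore respect the induced spin structures, which we omit from the notation.

\subsection{Heavy trees}\label{subsec:heavy}

A framed knot in $M$ is \emph{deep} if it lies in $\Gamma_m\pi_1(M)$ and its self-linking number is even. A leaf has \emph{weight} $m$ if it is deep, and weight $1$ otherwise. A tree of positive degree is \emph{heavy} if the total weight of its leaves is at least $2m$. If any one leaf of a heavy tree is discarded, the others still weigh at least $m$.

\begin{lemma}\label{lem:deep}
Let $T\subset M$ be a heavy tree. A deep knot of $M$ that is disjoint from $T$ is deep in $M_T$.
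\end{lemma}

\begin{proof}
The self-linking number is unchanged, by (C4). Let $P$ be the fundamental group of the exterior of $T$. The kernel of $P\to\pi_1(M)$ is normally generated by the meridians of the leaves. Let $N$ be the normal subgroup that they generate in $G:=G_m(M_T)$. Every deep knot of $M$ in the exterior of $T$ has its image in $N$, so it suffices to prove that $N$ is trivial.

By Lemma \ref{lem:meridian}, the meridian of a leaf is an iterated commutator of conjugates of the parallels of the other leaves. If one of these leaves is deep, this commutator lies in $[N,G]$. Otherwise there are at least $m$ of them, and it is trivial. Thus $N=[N,G]$, and $N$ is trivial because $G$ is nilpotent.
\end{proof}

\begin{proposition}\label{prop:heavy}
If $T\subset M$ is a heavy tree, then $M_T\approx M$.
\end{proposition}

\begin{proof}
We use descending induction on the degree $d$ of $T$, for all manifolds at once. There is nothing to prove if $d\geq2m-2$. Otherwise $T$ has fewer than $2m$ leaves, so it has a deep leaf $u$. We show that $M_{\widetilde T}\approx M_T$ when $\widetilde T$ is obtained from $T$ by either of two modifications of $u$. Both keep $u$ deep, so that $\widetilde T$ is heavy too.

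\medskip\noindent\emph{Band sum with a commutator.}
Let $c$ bound a grope of class $m$ disjoint from $T$, and replace $u$ by a band sum with $c$. By (C1), $M_{\widetilde T}$ is obtained from $M_T$ by surgery along a basic clasper whose leaves are $c$ and a meridian of $u$. By Lemma \ref{lem:meridian} and (C2), this clasper is equivalent in $M_T$ to a tree of degree $d+m-1>d$. The leaves of this tree are the $m$ tips and the parallels of the leaves of $T$ other than $u$. It is heavy by Lemma \ref{lem:deep}, so the induction hypothesis applies.

\medskip\noindent\emph{Self-crossing change.}
Here $M_{\widetilde T}$ is obtained from $M_T$ by surgery along a basic clasper whose leaves $\ell,\ell'$ are both meridians of $u$. Apply Lemma \ref{lem:meridian} and (C2) to $\ell$. We get an equivalent tree $T'\subset M_T$ of degree $d$, whose leaves are $\ell'$ and the parallels of the leaves of $T$ other than $u$. Since $N(T)_T$ is a handlebody and $T'$ is a thickened graph, we can isotope $T'$ out of $N(T)_T$ while keeping $\ell'$ fixed. Then $T$ and $T'$ are disjoint trees in $M$, and $M_{\widetilde T}=M_{T\cup T'}$.

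The leaf $\ell'$ bounds a disk that meets $T$ once, in $u$, and that may meet $T'$. One crossing change between $\ell'$ and $u$ turns $\ell'$ into a $0$--framed leaf $\ell''$ bounding a disk in $M\setminus T$. Let $T''$ be the tree so obtained from $T'$. Lemma \ref{lem:Levine}, applied in $M_T$, gives
$$M_{T\cup T''}\approx M_T.$$
Note that $T''$ is heavy in $M_T$: the leaf $\ell''$ is deep, and the other leaves weigh at least $m$ by Lemma \ref{lem:deep}.

To undo this crossing change, we perform surgery along a basic clasper whose leaves are a meridian of $u$ and a meridian of $\ell''$. By Lemma \ref{lem:meridian}, these leaves bound gropes in $M_{T\cup T''}$. The two gropes are disjoint, because $N(T)$ and $N(T'')$ are disjoint. By (C2), the clasper is equivalent to a tree of degree $2d>d$, whose leaves are the parallels of the leaves of $T\cup T''$ other than $u$ and $\ell''$. Lemma \ref{lem:deep}, applied to $T$ and then to $T''$, shows that they weigh at least $m+m$ in $M_{T\cup T''}$. By the induction hypothesis,
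$$M_{\widetilde T}=M_{T\cup T'}\approx M_{T\cup T''}\approx M_T.$$

\medskip
We can now conclude. Since $u\in\Gamma_m\pi_1(M)$, modifications of the first kind make $u$ null-homotopic. Self-crossing changes, along arcs that avoid the rest of $T$, then make it an unknot in $M$. Its framing is even, and a crossing change at a kink alters it by $\pm2$, so we can make it zero. Lemma \ref{lem:Levine} completes the proof.
\end{proof}

\subsection{Links with hyperbolic linking matrix}\label{subsec:links}

\begin{proposition}\label{prop:links}
Let $L\subset M$ be an $m$--admissible link whose linking matrix $Q$ is a sum of blocks $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Give $M_L$ the spin structure that agrees with that of $M$ outside $L$. Then $M_L\approx M$.
\end{proposition}

\begin{proof}
Consider the following moves on links with null-homologous components:
\begin{itemize}
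\item[(I)] band sum of a component with the boundary of a grope of class $m$ disjoint from the link;
\item[(II)] surgery along a $Y$--graph of which two leaves are meridians of the link.
\end{itemize}
They preserve the linking matrix and $m$--admissibility. By (C1) and (C2), move (I) is a surgery along a tree with one meridian leaf and $m$ other leaves. The $i$--th meridian of $L$ is deep in $M_L$: it lies in $\Gamma_m$ by Lemma \ref{lem:trace}, and its self-linking number is $-(Q^{-1})_{ii}=0$. So each move changes $M_L$ by surgery along a heavy tree. By Proposition \ref{prop:heavy}, it preserves the $\approx$--class of $M_L$.

Let $L_0$ be a split union of $0$--framed Hopf links in a ball, with linking matrix $Q$. Then $M_{L_0}=M$. After moves (I), we can assume that $L$ is homotopic to $L_0$. It remains to show that homotopic links with equal linking numbers are related by moves (II). This is a variant of the theorem of Matveev and Murakami--Nakanishi \cite{Matveev,MN}. All components carry the $0$--framing, so we can ignore framings.

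We claim that, up to moves (II), the result of a crossing change between $L_i$ and $L_j$ depends only on its sign. A crossing change pushes a finger of $L_i$ along a band and clasps its end around $L_j$. For two crossing changes of the same sign, we can assume after an isotopy that the bands agree near both ends. One band is then obtained from the other by isotopies and band sums with framed knots, since such sums can alter its homotopy class, its crossings and its number of full twists. By (C1), each band sum is a surgery along a basic clasper with one leaf $\ell$ encircling the finger. Slide $\ell$ next to the clasp, and tube its disk along the end of the finger. We get a genus one surface in the link complement, whose standard curves are meridians of $L_i$ and $L_j$. By (C2), this surgery is a move (II), which proves the claim.

A crossing change can be performed away from any given $Y$--graph or other crossing change. So the crossing changes of sign $\pm$ between $L_i$ and $L_j$ define commuting operators $c_{ij}^{\pm1}$ on the set of links modulo (II). We have $c_{ii}=1$, as a crossing change at a kink shows. In a homotopy between links with equal linking numbers, the total exponent of $c_{ij}$ is zero for $i\neq j$. The two links are thus related by moves (II).
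\end{proof}

\subsection{Closed manifolds: proof of Theorem \ref{th:Yk}}

The conditions are preserved by $Y_k$--equivalence, by Corollary \ref{cor:invariance} and \cite[Corollary 3.6]{Mas}. They are preserved by a homology cobordism, since it has signature zero and its ends induce isomorphisms on $G_m$ by Stallings' theorem.

Conversely, assume that they hold. If $k=2m-3$, Lemma \ref{lem:tori} allows us to modify $M'$ by $Y_k$--moves until $\psi_*\mu_m(M,\sigma)=\mu_m(M',\sigma')$. So, for either parity of $k$, there is a connected spin cobordism from $M$ to $M'$ over $BG_m(M)$. Its signature is divisible by $16$, because the Rochlin invariants agree. Lemma \ref{lem:trading} and Proposition \ref{prop:links} give $(M,\sigma)\approx(M',\sigma')$. This suffices, since $2m-2\geq k$. \qed

\begin{example}\label{ex:sharp}
Let $M$ be the $3$--torus. Let $M'$ be obtained by replacing a neighborhood of a coordinate circle $t$ by the exterior of the square knot, exchanging meridian and longitude. These manifolds are homology cobordant. They have the same $\lambda$, which depends only on the cohomology ring when $b_1=3$ \cite{Lescop1}. Their Alexander polynomials are $\Delta=1$ and $\Delta'=(t-1+t^{-1})^2$.

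Suppose that they are $Y_4$--equivalent. Then they have Heegaard splittings, of genus $g$ say, whose gluing maps differ by an element of the fourth term of the lower central series of the Torelli group \cite{Habiro,Survey}. The relators of the two presentations of $\pi_1$ agree modulo $\Gamma_5$. So the Alexander matrices agree modulo $I^4$, where $I$ is the augmentation ideal of $\Z[\Z^3]$. These matrices have rank $g-3$ modulo $I$, so their minors of size $g-1$ agree modulo $I^5$.

Up to units, these minors are $(x_i-1)(y_j-1)\Delta$ and $(x_i-1)(y_j-1)\Delta'$, where $x_i,y_j\in\Z^3$ are the classes of the handles of the two handlebodies \cite{Turaev}. Choosing $x_i,y_j\neq1$, we get $\Delta'=\pm h$ modulo $I^3$ for some $h\in\Z^3$. This is impossible, as $\Delta'=1+2(t-1)^2$ modulo $I^3$.
\end{example}

\subsection{Homology cylinders: proof of Corollary \ref{cor:Arf}}

Let $\Sigma$ be a surface with one boundary component. Set $U=\Sigma\times[-1,1]$, $F=\pi_1(\Sigma)$, $m=2n+2$ and $G=F/\Gamma_mF$, and fix a spin structure on $U$. An element of $\mathsf K_{4n+1}$ is represented by a homology cylinder $C$ that is $Y_{2m-3}$--equivalent to $U$ and acts trivially on $F/\Gamma_{2m-1}F$. Two such cylinders represent the same element if they are $Y_{2m-2}$--cobordant.

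The closed spin manifold $C\cup_\partial(-U)$ maps to $BG$, and defines a class $\theta(C)\in\Omega_3^{\Spin}(G)$. If $\theta(C)=\theta(C')$, then $C'\cup_\partial(-C)$ bounds a spin $4$--manifold over $BG$. Its signature is divisible by $16$, since $C'\cup_\partial(-C)$ is $Y_2$--equivalent to $\partial(U\times[0,1])$. By Lemma \ref{lem:trading} and Proposition \ref{prop:links}, $C\approx C'$. So $|\mathsf K_{4n+1}|$ is at most the number of values of $\theta$.

The image of $\theta(C)$ in $H_3(G)$ comes from $H_3(F/\Gamma_{2m-1}F)$. It vanishes, because Igusa and Orr proved that $H_3(F/\Gamma_{2m-1}F)\to H_3(F/\Gamma_mF)$ is zero \cite{IO}. The image of $\theta(C)$ in $\Omega_3^{\Spin}(F/\Gamma_2F)$ vanishes too, by Corollary \ref{cor:invariance} for $k=2$.

Besides $H_3(G)$, the Atiyah--Hirzebruch spectral sequence for $\Omega_3^{\Spin}(G)$ involves only $H_2(G;\Z_2)$ and $H_1(G;\Z_2)$. The latter injects into $\Omega_3^{\Spin}(F/\Gamma_2F)$, as one sees by projecting to $\Omega_3^{\Spin}(\Z)=\Z_2$. Hence the values of $\theta$ lie in a subgroup that embeds in a subquotient of $H_2(G;\Z_2)=\mathfrak L_m\otimes\Z_2$. We obtain $|\mathsf K_{4n+1}|\leq|\mathfrak L_{2n+2}\otimes\Z_2|$, and (\ref{eq:CST}) shows that $a_{n+1}=0$. \qed

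\section{Appendix}

\begin{lemma}\label{lem:Whitehead}
For any finitely generated Abelian group $X$, the sequence
$$0\longrightarrow\TT(X)\longrightarrow\DD(X)\longrightarrow\Lambda^2X\otimes\Z_2\longrightarrow0$$
is exact, where the last map sends $\gamma(\omega)$ to $\omega\otimes1$.
\end{lemma}

\begin{proof}
We first check that $0\to S^2E\to\Wh(E)\to E\otimes\Z_2\to0$ is exact for every finitely generated Abelian group $E$. On a direct sum $E_1\oplus E_2$, both $S^2$ and $\Wh$ have the cross term $E_1\otimes E_2$, on which the first map is the identity. So we can assume that $E$ is cyclic, with generator $e$. Then $S^2E\simeq E$ is generated by $e\cdot e$, which maps to $2\gamma(e)$. The group $\Wh(E)$ is generated by $\gamma(e)$. It is $\Z$ if $E=\Z$, it is $\Z_n$ if $E=\Z_n$ with $n$ odd, and it is $\Z_{2n}$ if $E=\Z_n$ with $n$ even. Exactness holds in each case.

The lemma follows by taking $E=\Lambda^2X$ and dividing the first two terms by their common subgroup IHX.
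\end{proof}

\begin{thebibliography}{99}

\bibitem{CGO} T. Cochran, A. Gerges, K. Orr, \emph{Dehn surgery equivalence relations on $3$--manifolds}, Math. Proc. Cambridge Philos. Soc. 131 (2001).

\bibitem{CST} J. Conant, R. Schneiderman, P. Teichner, \emph{Geometric filtrations of string links and homology cylinders}, Quantum Topol. 7 (2016); arXiv:1202.2482.

\bibitem{CT} J. Conant, P. Teichner, \emph{Grope cobordism of classical knots}, Topology 43 (2004).

\bibitem{FMS} Q. Faes, G. Massuyeau, M. Sato, \emph{On the Sp-structure of the torsion of the Lie algebra of homology cylinders}, arXiv:2609.26409.

\bibitem{GGP} S. Garoufalidis, M. Goussarov, M. Polyak, \emph{Calculus of clovers and finite type invariants of $3$--manifolds}, Geom. Topol. 5 (2001).

\bibitem{Habiro} K. Habiro, \emph{Claspers and finite type invariants of links}, Geom. Topol. 4 (2000).

\bibitem{Heap} A. Heap, \emph{Bordism invariants of the mapping class group}, Topology 45 (2006).

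\bibitem{IO} K. Igusa, K. Orr, \emph{Links, pictures and the homology of nilpotent groups}, Topology 40 (2001).

\bibitem{KM} Y. Kuno, G. Massuyeau, \emph{Generalized Dehn twists on surfaces and homology cylinders}, Algebr. Geom. Topol. 21 (2021).

\bibitem{Lescop1} C. Lescop, \emph{Global surgery formula for the Casson--Walker invariant}, Ann. of Math. Studies 140, Princeton University Press (1996).

\bibitem{Lescop2} C. Lescop, \emph{A sum formula for the Casson--Walker invariant}, Invent. Math. 133 (1998).

\bibitem{Levine} J. Levine, \emph{Homology cylinders: an enlargement of the mapping class group}, Algebr. Geom. Topol. 1 (2001).

\bibitem{Mas} G. Massuyeau, \emph{Cohomology rings, Rochlin function, linking pairing and the Goussarov--Habiro theory of three--manifolds}, Algebr. Geom. Topol. 3 (2003), 1139--1166.

\bibitem{Torsion} G. Massuyeau, \emph{Some finiteness properties for the Reidemeister--Turaev torsion of three-manifolds}, J. Knot Theory Ramifications 19 (2010).

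\bibitem{Survey} G. Massuyeau, \emph{Surgery equivalence relations for $3$--manifolds}, Winter Braids Lect. Notes 8 (2021); arXiv:2301.12428.

\bibitem{MM1} G. Massuyeau, J.-B. Meilhan, \emph{Characterization of $Y_2$--equivalence for homology cylinders}, J. Knot Theory Ramifications 12 (2003).

\bibitem{MM2} G. Massuyeau, J.-B. Meilhan, \emph{Equivalence relations for homology cylinders and the core of the Casson invariant}, Trans. Amer. Math. Soc. 365 (2013), 5431--5502.

\bibitem{Matveev} S. Matveev, \emph{Generalized surgery of three-dimensional manifolds and representations of homology spheres}, Math. Notes 42 (1987).

\bibitem{Morita} S. Morita, \emph{Casson's invariant for homology $3$--spheres and characteristic classes of surface bundles I}, Topology 28 (1989).

\bibitem{MN} H. Murakami, Y. Nakanishi, \emph{On a certain move generating link-homology}, Math. Ann. 284 (1989).

\bibitem{NSS} Y. Nozaki, M. Sato, M. Suzuki, \emph{Abelian quotients of the $Y$--filtration on the homology cylinders via the LMO functor}, Geom. Topol. 26 (2022).

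\bibitem{Ohtsuki} T. Ohtsuki (editor), \emph{Problems on invariants of knots and $3$--manifolds}, Geom. Topol. Monogr. 4; arXiv:math/0406190.

\bibitem{Pitsch} W. Pitsch, \emph{Integral homology $3$--spheres and the Johnson filtration}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem{Turaev} V. Turaev, \emph{Torsions of $3$--dimensional manifolds}, Progress in Mathematics 208, Birkh\"auser (2002).

\end{thebibliography}

\end{document}
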